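\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Jump}[1]{[\![#1]\!]}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}

\begin{document}

\title[Convergence for the Navier-Stokes-Mullins-Sekerka System]
{Convergence to Equilibrium for a Two-Phase Navier-Stokes-Mullins-Sekerka System with Finite-Energy Data}
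\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long-time behavior of a class of global weak solutions of the Navier-Stokes/Mullins-Sekerka system, for arbitrary data of finite energy. In three dimensions, an interface that does not approach the wall converges to one fixed union of equal spheres. The rate is $e^{-ct}$ if the spheres are disjoint and $e^{-c\sqrt t}$ if they touch. In a planar analytic domain every solution converges. Spheres are exponentially stable under perturbations that are small in energy only. The main tool is a quantitative Alexandrov inequality in $\R^3$ that allows tangent spheres and carries an optimal logarithmic factor.
\end{abstract}
\maketitle

\section{Introduction}

Two viscous incompressible fluids of density one occupy the regions $\Omega^\pm(t)$ of a bounded domain $\Omega\subset\R^n$, $n=2,3$, with $C^4$-boundary. Let $\Gamma(t)$ be their interface, $\nu$ its normal pointing out of $\Omega^+(t)$, $V$ its normal velocity, and $H$ the sum of its principal curvatures, positive if $\Omega^+(t)$ is a ball. We write $\Jump{\cdot}$ for the jump in the direction of $\nu$, and $T(v,p)=2\eta^\pm Dv-pI$ for the stress tensor, with viscosities $\eta^\pm>0$. The velocity $v$, the pressure $p$ and the chemical potential $\mu$ solve
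\begin{alignat}{2}
\partial_tv+v\cdot\nabla v=\Div T(v,p),\quad \Div v=0,\quad \Delta\mu&=0&\quad&\text{in }\Omega^\pm(t),\label{eq:1}\\
\Jump{T(v,p)}\nu=\sigma H\nu,\quad V-v\cdot\nu=m\Jump{\partial_\nu\mu},\quad \mu&=\sigma H&&\text{on }\Gamma(t),\label{eq:2}\\
v=0,\quad \nu_\Omega\cdot\nabla\mu&=0&&\text{on }\partial\Omega,\label{eq:3}
\end{alignat}
with $\Jump v=0$, $\Jump\mu=0$ and initial data $v_0$, $\Omega^+(0)=E_0$. Where $\Gamma(t)$ meets $\partial\Omega$, it does so at a right angle. We rescale space and time so that the surface tension $\sigma$ and the mobility $m$ equal one.

Abels and Wilke \cite{AW}, who use the opposite signs for $H$ and $\mu$, constructed local strong solutions of \eqref{eq:1}--\eqref{eq:3}. They proved exponential convergence to a sphere if $v_0$ is small in $H^1$ and $\Gamma(0)$ is a small $W^{4-4/p}_p$-graph over a sphere, $p>3$. Rauchecker and Wilke \cite{RW} obtained perturbative results with boundary contact. Global weak solutions are due to Abels and R\"oger \cite{AR} and, with a sharp energy inequality and different densities, to Abels and Poiatti \cite{AP}. For $m=0$, convergence of large solutions is known provided that they do not develop singularities \cite{KPW}.

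More is known for the Mullins-Sekerka flow alone, on a torus. Exponential convergence of flat flows in two dimensions is proved in \cite{JMPS,ADK}. In three dimensions, Julin, Morini, Oronzio and Spadaro \cite{JMOS} show that on a large torus the flow approaches a union of equal balls with time-dependent centers. They obtain convergence to a fixed limit \emph{if the balls stay uniformly apart}. Under the same assumption, Fusco, Julin and Morini \cite{FJM} prove eventual smoothness. The assumption comes from the underlying inequality $P(E)-P(B)\le C\|H-\bar H\|_{L^2}^2$ of \cite{JMOS}, which requires the perimeter of $E$ to lie strictly below that of two balls. The related estimate in \cite{FZ} also concerns a single ball.

Our aim is to remove the smallness, regularity and separation assumptions. We work with a class of weak solutions that contains the global strong solutions and is nonempty for all data of finite energy. For this class we prove the following.
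\begin{itemize}
\item Unless the interface approaches $\partial\Omega$, the solution converges to a single union of equal spheres, which may touch (Theorem~\ref{thm:main}(i)).
\item If $n=2$ and $\partial\Omega$ is analytic, every solution converges to a single equilibrium, with no further hypothesis (Theorem~\ref{thm:main}(ii)).
\item The stability of spheres from \cite{AW} holds for perturbations that are small only in $L^2$, volume and perimeter (Theorem~\ref{thm:stab}).
\end{itemize}
We do not settle the three-dimensional case in which the interface approaches the wall. Nor do we claim that the rate $e^{-c\sqrt t}$ is attained, or that weak solutions become smooth.

The main step is geometric. If $E\subset\R^3$ has bounded perimeter and $\|H-\lambda\|_{L^2(\partial E)}\le\eps$, then $E$ is close to $N$ equal balls by a theorem of Julin and Niinikoski \cite{JN}. We show that its perimeter exceeds that of $N$ equal balls of the same total volume by at most $C\eps^2\log(1/\eps)$. The logarithm cannot be removed: a catenoidal neck between two spheres transmits a force of order $\eps$ over a distance of order $\eps\log(1/\eps)$. In the proof we first locate the balls by means of the distance function to $\partial E$. This starts from the Montiel-Ros argument \cite{MR}, as in \cite{DM,JN}, and uses a $P$-function in the manner of Weinberger \cite{We}. A truncation argument of De Giorgi-Stampacchia type then confines the rest of the surface. Finally, an explicit pair of vector fields controls the area at the points of tangency, with no information on the number or topology of the necks.

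The paper is organized as follows. Section~\ref{sec:prelim} contains known results, density estimates and the definition of weak solutions. The geometric inequality and its optimality are proved in Section~\ref{sec:alex}. In Section~\ref{sec:grad} we derive gradient inequalities in $\Omega$, and in Section~\ref{sec:qual} we deduce the main theorems by \L{}ojasiewicz's method. Weak solutions are constructed in the appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and Known Results}
We write $P(E)$ for the perimeter and $P(E;\Omega)$ for the relative perimeter. The perimeter of $N$ disjoint equal balls of total volume $V$ is $P_N(V)$. Integrals over hypersurfaces are taken with respect to $\cH^{n-1}$. The norm of $L^2(\Omega)$ is $\|\cdot\|$, and $\|\cdot\|_{-1}$ is the norm dual to $\|\nabla\cdot\|$.

Let $\chi,\chi'$ be characteristic functions with equal mass and perimeter at most $M$. Testing $\chi-\chi'$ with its mollification at scale $r$ gives $\|\chi-\chi'\|_{L^1}\le Cr+Cr^{-1/2}\|\chi-\chi'\|_{-1}$. Hence
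\begin{equation}\label{eq:interp}
\|\chi-\chi'\|_{L^1}\le C\|\chi-\chi'\|_{-1}^{2/3}.
\end{equation}

Let $E\subset\R^n$ be bounded and open with $C^2$-boundary. Suppose that $P(E)\le M$, $|E|\ge1/M$ and $\|H-\lambda\|_{L^2(\partial E)}\le\eps$ for some $\lambda\in\R$. We use three known facts, with constants depending on $M$.
\begin{enumerate}
\item[(K1)] \cite[Theorem 1.2]{JN} If $n=3$ and $\eps\le\eps_0$, then $1/C\le\lambda\le C$, and there is a union $F$ of $N\le C$ disjoint open balls of radius $2/\lambda$ with
\[
\sup_{E\triangle F}\dist(\cdot,\partial F)+|P(E)-P(F)|\le C\eps^{c}.
\]
\item[(K2)] \cite[Theorem 1.1]{JMOS} If $n=3$ and $P(E)\le P_2(|E|)-1/M$, then $P(E)\le P_1(|E|)+C\eps^2$.
\item[(K3)] \cite[Theorem 1.1]{JMPS} If $n=2$, then $\min_N|P(E)-P_N(|E|)|\le C\eps^2$.
\end{enumerate}
For $n=2$ and bounded $\lambda$ the analogue of (K1) is elementary. Each component of $\partial E$ has total turning $\pm2\pi$, so it is $C^1$-close to a circle of signed curvature $\lambda$. All components thus have the same orientation, and none encloses another.

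\subsection{Regular Pairs and Weak Solutions}
Let $E\subset\Omega$ be open, $w\in H^1(\Omega)\cap C(\overline\Omega)$ and $\Sigma=\overline{\partial E\cap\Omega}$. We call $(E,w)$ a \emph{regular pair} if the following holds. The set $\Sigma$ is a compact $C^1$-hypersurface separating $E$ from $\Omega\setminus\overline E$. Its boundary is $\Sigma\cap\partial\Omega$, possibly empty, and there it is orthogonal to $\partial\Omega$. In $\Omega$ it is of class $C^2$, with $H=w$. For $C^1$-fields $Y$ tangent to $\partial\Omega$ we then have
\begin{equation}\label{eq:GT}
\int_\Sigma\Div_\Sigma Y=\int_E\Div(wY)\,dx.
\end{equation}
The next lemma is the density estimate of Sch\"atzle \cite{Sch}, up to the boundary; cf.\ \cite{HS}.

\begin{lemma}\label{lem:density}
Let $(E,w)$ be a regular pair with $P(E;\Omega)\le M$ and $1/M\le|E|\le|\Omega|-1/M$, and let $\lambda$ be the mean of $w$. Then $|\lambda|\le C(1+\|\nabla w\|)$. If also $\|\nabla w\|\le M$, then for $x_0\in\Sigma$ and $r\le1$
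\[
cr^{n-1}\le\cH^{n-1}(\Sigma\cap B_r(x_0))\le Cr^{n-1},\qquad \|H-\lambda\|_{L^2(\Sigma)}\le C\|\nabla w\|.
\]
\end{lemma}

\begin{proof}
By compactness in $L^1$ there is $Y\in C_0^\infty(\Omega)^n$ with $\|Y\|_{C^1}\le C$ and $\int_E\Div Y\ge1$. Inserting it in \eqref{eq:GT} bounds $\lambda$.

Let $\varphi$ be smooth and nonincreasing, with $\varphi=1$ on $[0,\frac12]$ and $\varphi=0$ on $[1,\infty)$. Put $I(r)=\int_\Sigma\varphi(|x-x_0|/r)$. If $r\le\dist(x_0,\partial\Omega)$, let $X=x-x_0$. If $x_0\in\partial\Omega$, let $X$ be the pull-back of the radial field under a chart flattening $\partial\Omega$. In both cases $\nabla X=\mathrm{Id}+O(|x-x_0|)$. We take $Y=\varphi(|x-x_0|/r)X$ in \eqref{eq:GT} and use $H^1\hookrightarrow L^6$ to find
\[
(n-1-Cr)I-(1+Cr)rI'\le Cr^{n-1/2},\qquad\text{hence}\qquad (e^{Cr}r^{1-n}I)'\ge-Cr^{-1/2}.
\]
For an interior point, apply this up to the radius $\dist(x_0,\partial\Omega)$, and for larger radii apply it at the nearest boundary point. This gives both density bounds. The upper bound implies $\int_\Sigma|u|\le C\|u\|_{W^1_1(\Omega)}$ by \cite{MZ}. We take $u=(w-\lambda)^2$.
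\end{proof}

Let $\chi$ be a characteristic function, $\fa$ a measure on $\overline\Omega$, $\mu\in H^1(\Omega)$ and $S\ge0$. We call $(\chi,\fa,\mu,S)$ \emph{admissible} if there are regular pairs $(E_k,w_k)$ with $|E_k|=\int_\Omega\chi$ such that
\begin{gather*}
\chi_{E_k}\to\chi\ \text{in }L^1,\qquad \cH^{n-1}\llcorner\Sigma_k\overset{*}{\rightharpoonup}\fa,\qquad \limsup_k\|\nabla w_k\|\le S,\\
\int_{E_k}\Div(w_kY)\to\int_\Omega\chi\Div(\mu Y)\quad\text{for all }Y\in C_0^\infty(\Omega)^n.
\end{gather*}
This is the law $\mu=H$ in relaxed form. The measure $\fa$ counts the area of the interface with multiplicity.

\begin{definition}\label{def:weak}
Let $v_0\in L^2_\sigma(\Omega)$, and let $E_0\subset\Omega$ have finite perimeter, with $0<|E_0|<|\Omega|$. A \emph{weak solution} consists of a weakly continuous $v\in L^\infty(0,\infty;L^2_\sigma)\cap L^2(0,\infty;H^1_0)$, a family of characteristic functions $\chi\in C([0,\infty);L^1)$, and $\mu\in L^2_{\rm loc}([0,\infty);H^1)$, together with $\fa_t$ and $S(t)$. We require $v(0)=v_0$, $\chi(0)=\chi_{E_0}$ and the following, where $\eta=\eta^+\chi+\eta^-(1-\chi)$.
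\begin{enumerate}
\item[(W1)] The equation $\partial_tv+v\cdot\nabla v-\Div(2\eta Dv)=-\chi\nabla\mu$ holds against solenoidal test functions. For a.e.\ $t'$ and all $t>t'$,
\[
\tfrac12\|v(t)\|^2+\int_{t'}^t\!\int_\Omega\bigl(2\eta|Dv|^2+\chi v\cdot\nabla\mu\bigr)\le\tfrac12\|v(t')\|^2.
\]
\item[(W2)] The equation $\partial_t\chi+\Div(\chi v)=\Delta\mu$ holds in $H^1(\Omega)'$, with no flux through $\partial\Omega$.
\item[(W3)] The quadruple $(\chi(t),\fa_t,\mu(t),S(t))$ is admissible for a.e.\ $t$. We put $A(t)=\fa_t(\overline\Omega)$.
\item[(W4)] The function $\frac12\|v\|^2+A$ agrees a.e.\ with a nonincreasing, right-continuous function $\cE$. It satisfies $\cE(0)\le\frac12\|v_0\|^2+P(E_0;\Omega)$ and
\[
\cD:=-\cE'\ge\int_\Omega2\eta|Dv|^2+\tfrac12\|\nabla\mu\|^2+\tfrac12S^2\quad\text{a.e.}
\]
\end{enumerate}
\end{definition}

\begin{remark}
Weak solutions exist for all such data by Theorem~\ref{thm:exist}. A global strong solution in the sense of \cite{AW} is a weak solution, with $\fa_t=\cH^{n-1}\llcorner\Gamma(t)$ and $S=\|\nabla\mu\|$.

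The inequality in (W4) is of De Giorgi type, as in \cite{HS,AP}. Condition (W3) is stronger than requiring \eqref{eq:GT} for some varifold, and our theorems are stated for Definition~\ref{def:weak} only. Some such restriction is needed. Indeed, the standard double bubble with equal chambers, both filled with the same fluid, satisfies the varifold identity with constant $\mu$.
\end{remark}

\section{A Quantitative Alexandrov Inequality with Bubbling}\label{sec:alex}

This section is devoted to the following estimate.

\begin{theorem}\label{thm:alex}
For every $M>0$ there are $\eps_0,C>0$ with the following property. Let $E\subset\R^3$ be bounded and open with $C^2$-boundary, $P(E)\le M$ and $|E|\ge1/M$. Suppose that $\|H-\lambda\|_{L^2(\partial E)}\le\eps$ for some $\lambda\in\R$ and $0<\eps\le\eps_0$, and let $N$ be as in {\rm(K1)}. Then
\[
P(E)\le P_N(|E|)+C\eps^2\log(1/\eps).
\]
\end{theorem}

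By scaling we may assume $\lambda=2$. We put
\[
\Sigma=\partial E,\qquad f=H-2,\qquad s=\eps\log(1/\eps).
\]
The symbol $o(1)$ denotes quantities that tend to zero with $\eps$, uniformly in $E$. Let $y_1,\dots,y_N$ be the centers from (K1). After translating the parts of $E$ that lie far from each other, we may assume $E\subset B_C(0)$. By (K1), the function $\delta=\dist(\cdot,\R^3\setminus E)$ satisfies
\begin{equation}\label{eq:rough}
\delta(x)=\max_i(1-|x-y_i|)_++o(1).
\end{equation}

For $y\in\Sigma$ with principal curvatures $\kappa_1,\kappa_2$, let
\[
\tau(y)=\sup\{t:\delta(y-t\nu)=t\},\qquad J=(1-t\kappa_1)(1-t\kappa_2).
\]
Then $\tau\le2$. For $t<\tau$ both factors of $J$ are positive, and the area formula gives
\begin{equation}\label{eq:rays}
\int_EG\,dx=\int_\Sigma\int_0^\tau G(y-t\nu)J\,dt .
\end{equation}
Moreover, for $t<\tau$, the inequalities between the means give
\begin{equation}\label{eq:means}
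J\le(1-tH/2)^2\le\bigl((1-t)_++|f|\bigr)^2,\qquad -\frac{\partial_tJ}{J}\ge\frac{H}{1-tH/2}.
\end{equation}

\begin{lemma}\label{lem:dist}
We have $|P(E)-3|E||\le C\eps$ and
\begin{equation}\label{eq:HK}
\int_\Sigma\int_0^\infty\bigl|1_{\{t<\tau\}}J-(1-t)_+^2\bigr|\,dt\le C\eps.
\end{equation}
In $E$, the function $\phi=\frac12(1-\delta)_+^2$ satisfies $|\nabla\phi|^2=2\phi$ and $\Delta\phi=3+\fm$. Here $\fm$ is a measure with $|\fm|(E)\le C\eps$, and $\fm\ge-g\,dx$ for some $g\ge0$ with $\|g\|_{L^2(E)}\le C\eps$.
\end{lemma}

\begin{proof}
The first claim follows from $2P(E)=\int_\Sigma Hx\cdot\nu=6|E|+\int_\Sigma fx\cdot\nu$. Without the absolute value, the integrand in \eqref{eq:HK} is at most $(2|f|+f^2)1_{\{t\le2\}}$, and its integral is $|E|-P(E)/3\ge-C\eps$. This proves \eqref{eq:HK}. By \eqref{eq:means} we also have $|\{\delta\ge1\}|\le\eps^2$.

Let $\tau_1=\min(\tau,1)$ and $\zeta\in C_0^\infty(E)$. At $y-t\nu$, $t<\tau_1$, we have $\nabla\phi=(1-t)\nu$. Integrating by parts along the rays in \eqref{eq:rays} gives
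\[
-\int_E\nabla\phi\cdot\nabla\zeta=\int_\Sigma\Bigl[(1-t)J\zeta\big|_{t=\tau_1}+\int_0^{\tau_1}\bigl(J-(1-t)\partial_tJ\bigr)\zeta\,dt\Bigr].
\]
So $\Delta\phi$ is a measure of total mass $P(E)$, and $\fm(E)=P(E)-3|E|\le C\eps$. The first term in the bracket is a nonnegative measure. By \eqref{eq:means},
\[
J-(1-t)\partial_tJ\ge\Bigl(3+\frac f{1-tH/2}\Bigr)J.
\]
We may thus take $g=|f|/(1-tH/2)$ on $\{\delta<1\}$ and $g=3$ on $\{\delta\ge1\}$. Since $g^2J\le f^2$ on the first set, $\|g\|_{L^2}\le C\eps$. The bound on $|\fm|(E)$ follows.
\end{proof}

\begin{lemma}\label{lem:centers}
There are points $x_i=y_i+o(1)$ such that
\[
B_{1-C\eps}(x_i)\subset E,\qquad |x_i-x_j|\ge2-Cs\quad(i\ne j),\qquad \bigl||E|-\tfrac{4\pi}3N\bigr|\le C\eps.
\]
Moreover, $\delta\le1-|x-x_i|+Cs$ in $\overline{B_{1/2}(x_i)}$, and $\psi_i=\phi-\frac12|x-x_i|^2$ satisfies
\begin{equation}\label{eq:psi}
\int_{B_{2/5}(x_i)}|\nabla\psi_i|\le C\eps,\qquad \int_{B_{2/5}(x_i)}|\nabla\psi_i|^2\le C\eps s.
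\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1.} In $B=B_{3/4}(y_i)$ write $\phi=\Phi+\phi_0$, where $\Delta\Phi=3$ in $B$ and $\phi_0=0$ on $\partial B$. By \eqref{eq:rough}, $\Phi=\frac12|x-y_i|^2+o(1)$ and $\phi_0=o(1)$. With the Green function $G$ of $B$ we have $\phi_0=-\int G(\cdot,y)\,d\fm(y)$. Therefore
\[
\phi_0\le C\eps,\qquad\|\phi_0\|_{W^1_1(B)}\le C\eps,\qquad\int_B|\nabla\phi_0|^2=-\int_B\phi_0\,d\fm\le C\eps.
\]
Since $|\nabla\phi|^2=2\phi$, the function
\[
\Pi:=|\nabla\Phi|^2-2\Phi=-2\nabla\phi\cdot\nabla\phi_0+|\nabla\phi_0|^2+2\phi_0
\]
satisfies $\|\Pi\|_{L^1(B)}\le C\eps$. Now $\Delta\Pi=2|\nabla^2\Phi-I|^2$, and $\nabla^2\Phi$ is harmonic. Testing with a cut-off function gives $|\nabla^2\Phi-I|\le C\sqrt\eps$ in $B_{2/3}(y_i)$.

Let $x_i$ be the minimum point of $\Phi$ and put $h=\Phi-\frac12|x-x_i|^2$. Then $h$ is harmonic, $\nabla h(x_i)=0$, and $|\nabla h|\le C\sqrt\eps$ in $B_{2/3}(y_i)$. The harmonic function
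\[
(x-x_i)\cdot\nabla h-h=\tfrac12(\Pi-|\nabla h|^2)
\]
is thus $O(\eps)$ in $L^1(B_{2/3}(y_i))$. The operator on the left multiplies the homogeneous part of $h$ of degree $l$ by $l-1$, and the part of degree one vanishes. By orthogonality and interior estimates, $\|h\|_{C^1(B_{3/5}(x_i))}\le C\eps$.

Consequently $\psi_i=h+\phi_0$ satisfies $\psi_i\le C\eps$ and $\|\psi_i\|_{W^1_1}\le C\eps$ on $B_{3/5}(x_i)$. In particular $\delta\ge\frac12-C\eps$ on $\partial B_{1/2}(x_i)$, which gives $B_{1-C\eps}(x_i)\subset E$.

\emph{Step 2.} The function $\delta+|x-x_i|-1$ is $2$-Lipschitz and nondecreasing along rays from $x_i$. Let $d=o(1)$ be its maximum on $\overline{B_{1/2}(x_i)}$, and suppose $d\ge\eps$. Then the function is at least $d/2$ in the $d/4$-neighborhood $U$ of a radial segment of length $1/20$ in $B_{3/5}(x_i)$. Hence $-\phi_0\ge cd-C\eps$ in $U$. The mean of $G(\cdot,y)$ over $U$ is at most $C\log(1/d)$, uniformly in $y$. So
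\[
cd\le C\eps+C\eps\log(1/d)\le Cs.
\]
This is the asserted bound for $\delta$, and it gives $|\psi_i|\le Cs$ in $B_{1/2}(x_i)$. For a cut-off function $\zeta$ we obtain
\[
\int\zeta|\nabla\psi_i|^2=-\int\zeta\psi_i\,d\fm+\tfrac12\int\psi_i^2\Delta\zeta\le C\eps s,
\]
which proves \eqref{eq:psi}.

\emph{Step 3.} Let $R=1-C\eps$ be the radius of the inner balls, and suppose $|x_i-x_j|=2D<2R$. Consider the point of $[x_i,x_j]$ at distance $\frac12$ from $x_i$. Its squared distance to the complement of the two inner balls is $(R-\frac12)^2+R-D$. Step 2 gives $R-D\le Cs$.

Finally, fix a nonzero Lipschitz function $\zeta\ge0$ supported in $[\frac23,\frac34]$, and put $c_\zeta=\int\zeta(t)(1-t)^2dt$. By \eqref{eq:rays} and \eqref{eq:HK}, $\int_E\zeta(\delta)=c_\zeta P(E)+O(\eps)$. By the $L^1$-bound for $\psi_i$, the same integral equals $4\pi Nc_\zeta+O(\eps)$. Hence $3|E|=P(E)+O(\eps)=4\pi N+O(\eps)$.
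\end{proof}

From now on $B_i=B_1(x_i)$, $n_i(x)=x-x_i$ and $e_i=n_i/|n_i|$.

\begin{lemma}\label{lem:tilt}
There is a partition of $\Sigma$ into Borel sets $\Sigma_i$ such that, with $\theta=\min(|\nu-n_i|,|\nu+n_i|)$ on $\Sigma_i$,
\begin{equation}\label{eq:tilt}
\sup_{\Sigma_i}\bigl||n_i|-1\bigr|\le Cs,\qquad\int_{\Sigma_i}|\nu-n_i|\le C\eps,\qquad\int_{\Sigma_i}\theta^2\le C\eps s.
\end{equation}
Moreover $E\subset\bigcup_iB_{1+Cs}(x_i)$.
\end{lemma}

\begin{proof}
The set $K=\{\delta\ge\frac56\}$ is the union of nonempty compact sets $K_i\subset B_{1/6+Cs}(x_i)$. We assign $y\in\Sigma$ to $\Sigma_i$ if $i$ is the least index such that $K_i$ contains a point of $K$ nearest to $y$. On $\Sigma$ put $b=\dist(\cdot,K)-\frac56\ge0$. Then $b(y)=0$ if and only if $\tau(y)\ge\frac56$, and in that case the nearest point is $y-\frac56\nu$. By \eqref{eq:HK},
\begin{equation}\label{eq:bad}
\cH^2(\{b>0\})\le C\eps.
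\end{equation}

\emph{Step 1.} Let $y\in\Sigma_i$ with $b(y)=0$, and let $t\in[\frac23,\frac34]$. Then $x=y-t\nu$ lies in $B_{2/5}(x_i)$, and $\nabla\psi_i(x)=\nu-n_i(y)$. Also $J\ge\frac1{100}$, because $\kappa_1,\kappa_2\le\frac65$. So \eqref{eq:rays} and \eqref{eq:psi} give both integral bounds in \eqref{eq:tilt} on $\{b=0\}$.

\emph{Step 2.} We show that $b\le Cs$. For $x\in K$ we have $\Delta_\Sigma|\cdot-x|\le3+|H|$. Taking the infimum, $\Delta_\Sigma b\le3+|H|$ in the weak sense. As $b$ is nonnegative and semiconcave in local charts, $|\nabla_\Sigma b|^2\le C_\Sigma b$ for some constant depending on $\Sigma$.

For $l\ge0$ and $k>0$ let $\varphi=\min\{(b-l)_+/k,1\}$. We test with $(1-\varphi)\min(b/r,1)$ and let $r\to0$. The term $r^{-1}\int_{\{0<b<r\}}|\nabla_\Sigma b|^2$ is at most $C_\Sigma\cH^2(\{0<b<r\})$, so it disappears. This leaves
\begin{equation}\label{eq:flux}
\frac1k\int_{\{l<b<l+k\}}|\nabla_\Sigma b|^2\le\int_{\{b>0\}}(3+|H|)\le C\eps.
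\end{equation}
We apply the Michael-Simon inequality $\|\varphi\|_{L^2(\Sigma)}\le C\int_\Sigma(|\nabla_\Sigma\varphi|+|H|\varphi)$, see \cite{MS}. Its last term is absorbed, since $\|H\|_{L^2(\{b>0\})}\le C\sqrt\eps$. With $\ell(l)=\cH^2(\{b>l\})$ we get
\begin{equation}\label{eq:iter}
\ell(l+k)^{1/2}\le\frac Ck\int_{\{l<b<l+k\}}|\nabla_\Sigma b|.
\end{equation}
By \eqref{eq:flux} and the Cauchy-Schwarz inequality, $\ell(l+k)\le C_1\eps k^{-1}\ell(l)$. Iterating with $k=2C_1\eps$ yields $\ell(l_0)\le\eps^2$ for some $l_0\le Cs$. Since $|\nabla_\Sigma b|\le1$, letting $k\to0$ in \eqref{eq:iter} also gives $\ell^{1/2}\le-C\ell'$ a.e. Hence $\ell(l_0+C\eps)=0$, that is, $b\le Cs$. By \eqref{eq:flux} we then have $\int_\Sigma|\nabla_\Sigma b|^2\le C\eps s$.

\emph{Step 3.} Let $y\in\Sigma_i$ have the nearest point $x\in K_i$, and put $e=(y-x)/|y-x|$. Then
\[
n_i(y)=(\tfrac56+b)e+(x-x_i),\qquad|x-x_i|\le\tfrac16+Cs,\qquad|n_i(y)|\ge1-C\eps.
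\]
This gives the first bound in \eqref{eq:tilt}. Squaring gives $e\cdot(x-x_i)\ge\frac16-Cs$, and hence $|n_i(y)-e|^2\le Cs$. Almost everywhere, $\nabla_\Sigma b$ is the tangential part of $e$. Thus $\theta^2\le C(|\nabla_\Sigma b|^2+s)$. Together with \eqref{eq:bad} and Step 2, this proves the integral bounds on $\{b>0\}$.

Lastly, at any point of $E$ at most two indices realize $\min_i|x-x_i|$. This function therefore has no local maximum in $E$, and its maximum over $\overline E$ is attained on $\Sigma$.
\end{proof}

Fix $C_0$ such that $B_{1-C_0s}(x_i)\subset E$ and $\overline E\subset\bigcup_iB_{1+C_0s}(x_i)$, and such that $||n_i|-1|<C_0s$ on $\Sigma_i$. We call $\{i,j\}$ a \emph{contact} if $g_{ij}:=|x_i-x_j|-2\le3C_0s$. In that case $|g_{ij}|\le Cs$. Let $Z_r$ be the union of the balls $B_r(z_{ij})$, where $z_{ij}=\frac12(x_i+x_j)$ and $\{i,j\}$ runs over all contacts. The points $z_{ij}$ have distance at least $\frac12$ from each other and from $\partial B_k$, $k\ne i,j$.

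Let $\varrho>0$ be a small absolute constant, fixed below, and let $\eps$ be small in terms of $\varrho$. Outside $Z_{\varrho/2}$ the closed balls $\overline{B_{1+C_0s}(x_i)}$ are disjoint. There, $E$ is the disjoint union of the sets $E_i=E\cap B_{1+C_0s}(x_i)$, and $\partial E_i=\Sigma_i$.

\begin{lemma}\label{lem:orient}
We have $\int_{\Sigma_i\setminus Z_\varrho}|\nu-n_i|^2\le C\eps s$ and $|(E_i\triangle B_i)\setminus Z_{2\varrho}|\le C\eps$.
\end{lemma}

\begin{proof}
On a ray from $x_i$ through a point of $(E_i\triangle B_i)\setminus Z_{2\varrho}$, the length of $E_i\triangle B_i$ is at most the sum of $||n_i|-1|$ over the intersections with $\Sigma_i$. The second claim thus follows from the area formula and \eqref{eq:tilt}.

For the first claim we use the idea of Allard's Lipschitz approximation \cite{Al}. For smooth $\varphi$ supported outside $Z_{\varrho/2}$, \eqref{eq:tilt} and the divergence theorem give
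\[
\int_{\Sigma_i}\varphi=\int_{\Sigma_i}\varphi\,e_i\cdot\nu+o(1)=\int_{\partial B_i}\varphi+o(1).
\]
So for a small fixed $r_0$ and $y\in\Sigma_i\setminus Z_\varrho$ we have $\cH^2(\Sigma_i\cap B_{r_0}(y))\le\pi r_0^2+o(1)$ and $\int_{\Sigma_i\cap B_{r_0}(y)}H^2\le Cr_0^2+o(1)$. Simon's monotonicity inequality \cite[Section 1]{Si} then gives
\begin{equation}\label{eq:ratio}
cr^2\le\cH^2(\Sigma_i\cap B_r(y))\le\tfrac32\pi r^2\qquad(r\le r_0).
\end{equation}
The same holds at points of $\Sigma_i$ within distance $Cs$ of $y$.

Let $\mathcal M$ be the set of those $y\in\Sigma_i\setminus Z_\varrho$ whose ray from $x_i$ meets $\Sigma_i$ in a second point $y'$. Put $r=|y-y'|\le Cs$. We claim that, for small $\eps$,
\begin{equation}\label{eq:twopoint}
\int_{\Sigma_i\cap B_{2r}(y)}\theta^2\ge cr^2.
\end{equation}
If not, take a sequence of counterexamples with $\eps\to0$ and $c\to0$. Rescale and rotate so that $y=0$ and $y'=(0,0,1)$. The integral of $H^2$ over $B_2(0)$ tends to zero. By Allard's compactness theorem, a subsequence converges in $B_2(0)$ to a stationary integral varifold with horizontal tangent planes. By \eqref{eq:ratio} its support contains $y$ and $y'$, and its mass is at most $6\pi$. By the constancy theorem it contains the horizontal discs through $y$ and $y'$, whose areas add up to $7\pi$. This contradiction proves \eqref{eq:twopoint}.

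Vitali's covering lemma, \eqref{eq:ratio} and \eqref{eq:twopoint} give $\cH^2(\mathcal M)\le C\int_{\Sigma_i}\theta^2\le C\eps s$. At any other point of $\Sigma_i\setminus Z_\varrho$ the ray leaves $E_i$. There $\nu\cdot n_i\ge0$, and so $|\nu-n_i|=\theta$.
\end{proof}

It remains to estimate the area near the contacts. For smooth vector fields $X,Y$ and unit vectors $\nu$ put
\[
\Lambda(x,\nu)=1-\Div Y+\nu\cdot(\nabla Y)\nu-X\cdot\nu,\qquad q=\Div X+2\Div Y-2.
\]
Let $\cF(A)=P(A)-2|A|$. For bounded open sets $A$ of class $C^2$, the divergence theorem gives
\begin{equation}\label{eq:G}
\cG(A):=\int_{\partial A}\Lambda(x,\nu)+\int_Aq=\cF(A)-\int_{\partial A}(H-2)\,Y\cdot\nu.
\end{equation}

\begin{lemma}\label{lem:fields}
For $x=(x',z)\in\R^2\times\R$ with $|x'|<1$, let $u=\sqrt{1-|x'|^2}$ and
\[
a=\frac{1+u+u^2}{3u(1+u)},\qquad\gamma=\frac{1+u+u^2}{3u^2},\qquad k=-\frac{1+4u+u^2}{3u^2(1+u)}.
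\]
Define $Y=(ax',\gamma z)$ and $X=(kx',z\,x'\cdot\nabla\gamma)$. Then $q=0$, and $Y$ is tangent to the hemispheres $z=\pm(1-u)$. Moreover, with $\xi=\nu'-x'$,
\begin{equation}\label{eq:square}
\Lambda(x,\nu)=-\xi\cdot Q\xi+\bigl(z\nu_3+u(1-u)\bigr)\nabla\gamma\cdot\xi,
\end{equation}
where $Q=\gamma I-\nabla'(ax')$ is symmetric and equals $\frac12I$ at $x'=0$.
\end{lemma}

\begin{proof}
Tangency is the identity $a|x'|^2=\gamma u(1-u)$. Using $\nabla u=-x'/u$ we compute
\begin{gather*}
\nabla\gamma=\frac{2+u}{3u^4}x',\qquad\Div'(ax')=\frac{1+2u^3}{3u^3},\qquad\Div'(kx')=-\frac{2+3u+u^3}{3u^4},\\
Qx'=\kappa x'\quad\text{with}\quad\kappa=\frac{u^3+3u^2-1}{3u^3(1+u)}.
\end{gather*}
This gives $\Div X=-2(1+u+u^2)/(3u^3)=2-2\Div Y$, so $q=0$. Substituting $\nu_3^2=1-|\nu'|^2$ and $\nu'=x'+\xi$, we find
\[
\Lambda=1-\Div'(ax')-(\kappa+k)|x'|^2-(2\kappa+k)x'\cdot\xi-\xi\cdot Q\xi+z\nu_3\nabla\gamma\cdot\xi.
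\]
Finally, $(\kappa+k)|x'|^2=1-\Div'(ax')$ and $(2\kappa+k)x'=-u(1-u)\nabla\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alex}]
At each contact we use coordinates with origin $z_{ij}$ in which the two centers are $(0,\pm(1+g_{ij}/2))$. We multiply the fields of Lemma~\ref{lem:fields} by a fixed cut-off function, equal to one on $B_{4\varrho}(0)$ and supported in $B_{5\varrho}(0)$. Let $X,Y$ be the sums of these fields over all contacts.

On $\Sigma_i$ we have $|Y\cdot n_i|\le Cs$, and so $|Y\cdot\nu|\le C(s+\theta)$. By \eqref{eq:G} and \eqref{eq:tilt},
\begin{equation}\label{eq:FG}
\cF(E)\le\cG(E)+C\eps s,\qquad\cG(B_i)=\tfrac{4\pi}3.
\end{equation}
Let $\vartheta$ be a fixed smooth function with values in $[0,1]$, with $\vartheta=0$ on $Z_{3\varrho}$ and $\vartheta=1$ outside $Z_{4\varrho}$.

\emph{Step 1: near the contacts.} On $\Sigma_i\cap Z_{4\varrho}$, say for the upper ball, we have $z=1-u+O(s)$ and $n_i=(x',-u+O(s))$. In particular $|\xi|\le|\nu-n_i|$. We claim that there
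\begin{equation}\label{eq:core}
\Lambda(x,\nu)\le C(\theta^2+s|\nu-n_i|).
\end{equation}
If $\theta=|\nu-n_i|$, then $|\xi|\le\theta$ and $z\nu_3+u(1-u)=O(s+\theta)$, so \eqref{eq:core} follows from \eqref{eq:square}. If $\theta=|\nu+n_i|$, then $2|x'|\le|\xi|+\theta$. The last term in \eqref{eq:square} is then at most
\[
C(|x'|^3+s)|\xi|\le C\varrho^2(|\xi|^2+\theta^2)+Cs|\xi|.
\]
We fix $\varrho$ so small that $\xi\cdot Q\xi$ absorbs $C\varrho^2|\xi|^2$. This proves \eqref{eq:core}, and \eqref{eq:tilt} gives
\[
\int_\Sigma(1-\vartheta)\Lambda\le C\eps s.
\]
On $\partial B_i\cap Z_{4\varrho}$ we have $\xi=0$, hence $\Lambda=0$.

\emph{Step 2: away from the contacts.} Put $\cG_\vartheta(A)=\int_{\partial A}\vartheta\Lambda+\int_Aq$. Since $q=0$ in $Z_{4\varrho}$, Step 1 gives
\[
\cG(E)\le\sum_i\cG_\vartheta(E_i)+C\eps s,\qquad\cG_\vartheta(B_i)=\tfrac{4\pi}3.
\]
Define a smooth field $W_i$ near $\partial B_i$ as follows. Its radial component is $\vartheta\Lambda(x,e_i)$. Its tangential part is the gradient of $\vartheta\Lambda(x,\cdot)$ on the unit sphere at the point $e_i$. Then $W_i=0$ in $Z_{3\varrho}$, and
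\[
|\vartheta\Lambda(x,\nu)-W_i\cdot\nu|\le C|\nu-e_i|^2 .
\]
By the divergence theorem and Lemma~\ref{lem:orient},
\begin{equation}\label{eq:outer}
\cG_\vartheta(E_i)-\cG_\vartheta(B_i)=\int(\chi_{E_i}-\chi_{B_i})(q+\Div W_i)\,dx+O(\eps s).
\end{equation}
Applied to smooth perturbations of $B_i$, the same computation shows that $q+\Div W_i$ on $\partial B_i$ is the first variation of $\cG_\vartheta$ at $B_i$.

Outside $Z_{5\varrho}$ we have $q+\Div W_i=2/|n_i|-2$, which vanishes on $\partial B_i$. In $B_{5\varrho}(z_{ij})$ it is a fixed smooth function of the local coordinates and of $g_{ij}$. If $g_{ij}=0$, it vanishes on $\partial B_i$ there as well. Indeed,
\[
\cG_\vartheta(A)=\cF(A)-\int_{\partial A}(H-2)Y\cdot\nu-\int_{\partial A}(1-\vartheta)\Lambda,
\]
and $\cF$ is stationary at $B_i$. By Lemma~\ref{lem:fields}, the other two integrands are sums of products of two factors that both vanish on $\partial B_i$ when $g_{ij}=0$.

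Since $|g_{ij}|\le Cs$, we conclude that $|q+\Div W_i|\le Cs$ on $E_i\triangle B_i$. As this function vanishes in $Z_{3\varrho}$, Lemma~\ref{lem:orient} shows that \eqref{eq:outer} is $O(\eps s)$.

\emph{Step 3.} By \eqref{eq:FG} we have proved $P(E)-2|E|\le\frac{4\pi}3N+C\eps s$. Write $|E|=\frac{4\pi}3Nr^3$, so that $|r-1|\le C\eps$ by Lemma~\ref{lem:centers}. Then
\[
P_N(|E|)-2|E|=\tfrac{4\pi}3N(3r^2-2r^3)\ge\tfrac{4\pi}3N-C\eps^2.
\]
Subtracting the two inequalities proves the theorem.
\end{proof}

\begin{proposition}\label{prop:sharp}
There are smooth sets $E_\eps\subset\R^3$, converging to two tangent unit balls as $\eps\to0$, with
\[
\|H-2\|_{L^2(\partial E_\eps)}\le C\eps,\qquad P(E_\eps)\ge P_2(|E_\eps|)+c\eps^2\log(1/\eps).
\]
\end{proposition}

\begin{proof}
Consider the unduloid with $H=2$ whose profile satisfies $r(1+r'^2)^{-1/2}=r^2+\eps$. Its radius varies between the roots $r_-<r_+$ of $r^2-r+\eps$. By Delaunay's construction, the axial distance from a neck to the next bulge is
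\[
L(\eps)=\int_0^{\pi/2}\sqrt{\sin^2t+4\eps\cos^2t}\,dt,\qquad\text{so}\qquad L'(\eps)\ge c\log(1/\eps).
\]
For this piece, lateral area minus twice the volume equals
\[
F(\eps)=2\pi\eps L+2\pi\int_{r_-}^{r_+}\sqrt{r^2-(r^2+\eps)^2}\,dr .
\]
The derivative of the last integral is $-L$. So $F(0)=\frac{2\pi}3$ and $F'=2\pi\eps L'$.

Join two such pieces at the neck, and close them with hemispheres of radius $r_+=1-O(\eps)$. The resulting $C^{1,1}$-set has $|H-2|\le C\eps$ and
\[
\cF=2F(\eps)+\tfrac{4\pi}3-O(\eps^2)\ge\tfrac{8\pi}3+c\eps^2\log(1/\eps).
\]
On the other hand, $P_2(V)-2V\le\frac{8\pi}3$ for every $V$. It remains to smooth the boundary in $C^1\cap W^2_2$.
\end{proof}

\section{Gradient Inequalities in a Container}\label{sec:grad}

Let $F$ be a union of $N\ge1$ disjoint open balls of equal radius, with $\partial F\subset\Omega$. We call either of the sets $F\cap\Omega$ and $\Omega\setminus\overline F$ a \emph{spherical state}. Its \emph{modulus} is $\omega(r)=r^2\log(1/r)$ if $n=3$ and two of the spheres touch, and $\omega(r)=r^2$ otherwise.

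If $(E,w)$ is a regular pair with $\Sigma\subset\Omega$, let $\hat E$ be the bounded open subset of $\R^n$ that lies on exactly one side of each component of $\Sigma$ and has boundary $\Sigma$. Then $\hat E\cap\Omega$ is $E$ or $\Omega\setminus\overline E$, and $\partial\hat E$ has mean curvature $\pm w$.

\begin{proposition}\label{prop:sph}
Let $E_*$ be a spherical state, with $F$, $N$ and $\omega$ as above. There are $\rho,C>0$ such that the following holds for every regular pair with
\[
|E\triangle E_*|+|P(E;\Omega)-P(F)|+\|\nabla w\|\le\rho.
\]
The interface $\Sigma$ lies within distance $\frac12\dist(\partial F,\partial\Omega)$ of $\partial F$, we have $|\hat E|-|F|=\pm(|E|-|E_*|)$, and
\[
P(E;\Omega)\le P_N(|\hat E|)+C\omega(\|\nabla w\|).
\]
\end{proposition}

\begin{proof}
As $\rho\to0$, the area measure of $\Sigma$ converges to that of $\partial F$. This follows from lower semicontinuity and the convergence of the total mass. By the lower density bound in Lemma~\ref{lem:density}, $\Sigma$ lies in an arbitrarily small neighborhood of $\partial F$. Outside this neighborhood $\hat E$ coincides with $F$, which gives the relation between the volumes.

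By Lemma~\ref{lem:density}, $\hat E$ satisfies the assumptions of (K1)--(K3) on the mean curvature with $\eps=C\|\nabla w\|$. The number of balls in (K1) and (K3) is $N$, since $P_N(V)$ is strictly increasing in $N$. Now use (K3) if $n=2$, and Theorem~\ref{thm:alex} if $n=3$ and two spheres touch. In the remaining case $\hat E$ splits into $N$ parts, each close to a ball in volume and perimeter. We apply (K2) to each part and use the concavity of $P_1$.
\end{proof}

In the plane, contact with the wall can be included.

\begin{proposition}\label{prop:plane}
Let $n=2$, let $\partial\Omega$ be real analytic, and let $0<V<|\Omega|$ and $M>0$. There are a finite set $\mathcal C\subset\R$ and constants $\alpha\in(1,2)$, $\rho,C>0$ such that
\[
\dist(P(E;\Omega),\mathcal C)\le C\|\nabla w\|^\alpha
\]
for all regular pairs with $|E|=V$, $P(E;\Omega)\le M$ and $\|\nabla w\|\le\rho$.
\end{proposition}

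\begin{proof}
Put $\eps=\|\nabla w\|$. By Lemma~\ref{lem:density}, $\|H-\lambda\|_{L^2(\Sigma)}\le C\eps$ with $|\lambda|\le C$. We orient $\Sigma$ with $E$ on its left. A closed component turns by $\pm2\pi$, and a short component with endpoints on $\partial\Omega$ turns by almost $\pi$. So the lengths of the components are bounded below, and their number is bounded.

Parametrize a component $\gamma$ on $[0,1]$ with constant speed. Integrating the curvature shows that $\gamma$ is $C\eps$-close in $C^1$ to a curve of constant curvature $\lambda$. If $\gamma$ is not closed, the opening angle of this curve is at most $2\pi-c$ in modulus. Otherwise it would pass through points just behind its starting point, and these lie outside $\overline\Omega$. In particular the endpoints of $\gamma$ have distance at least $c$. After a similarity that is $O(\eps)$-close to the identity, we obtain a curve $\tilde\gamma$ of constant curvature $\lambda+O(\eps)$ with $\|\gamma-\tilde\gamma\|_{C^1}\le C\eps$. It is a simple circle if $\gamma$ is closed. Otherwise it is an arc or segment with the same endpoints as $\gamma$.

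Let $z$ collect the radii of these circles, the opening angles of the arcs, and the arclength coordinates of the endpoints on $\partial\Omega$. Let $L(z)$ be the total length. Let $\mathcal A(z)$ be the integral of $\frac12(x_1dx_2-x_2dx_1)$ over the curves $\tilde\gamma$ and over the parts of $\partial\Omega$ that bound $E$. The latter contribution is a signed sum of values of an analytic primitive at the endpoints, plus one of finitely many constants. So there are finitely many combinatorial types. For each type, $(z,\lambda)$ lies in a fixed compact set, near which
\[
G(z,\lambda)=L(z)-\lambda(\mathcal A(z)-V)
\]
is analytic. No disjointness of the curves $\tilde\gamma$ is needed here.

Consider the functional $\int|\gamma'|-\frac\lambda2\int\gamma\wedge\gamma'$. For variations that are periodic or fix the endpoints, its first variation at $\tilde\gamma$ is $O(\eps)$. Taylor's formula in $C^1$ thus gives $P(E;\Omega)=G(z,\lambda)+O(\eps^2)$. Also $|\nabla G(z,\lambda)|\le C\eps$. Indeed, the curvatures of the curves $\tilde\gamma$ are $\lambda+O(\eps)$, their contact angles are $\frac\pi2+O(\eps)$, and $\mathcal A(z)=V+O(\eps)$.

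By \L{}ojasiewicz's inequality \cite{Lo}, near each critical point $|G-G_*|\le C|\nabla G|^\alpha$ for some $\alpha\in(1,2)$, where $G_*$ is the critical value. We cover the critical points in the compact sets by finitely many such neighborhoods. For small $\eps$ the point $(z,\lambda)$ lies in one of them.
\end{proof}

\section{Qualitative Behavior}\label{sec:qual}

We say that a weak solution \emph{approaches the wall} if, for every $d>0$, the set of times with $\dist(\spt\fa_t,\partial\Omega)\ge d$ has finite outer measure.

\begin{theorem}\label{thm:main}
Consider any weak solution with arbitrary data of finite energy.
\begin{enumerate}
\item[(i)] Let $n=2,3$, and suppose that the solution does not approach the wall. Then there are a spherical state $E_\infty$ and $C,c>0$ such that for a.e.\ $t>0$
\[
\|v(t)\|+\|\chi(t)-\chi_{E_\infty}\|_{L^1}+|A(t)-P(E_\infty;\Omega)|\le Ce^{-ct^\beta}.
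\]
Here $\beta=\frac12$ if $n=3$ and two of the spheres touch, and $\beta=1$ otherwise.
\item[(ii)] Let $n=2$ and let $\partial\Omega$ be real analytic. Then there are a set $E_\infty$ and $C,c>0$ such that for all $t\ge1$
\[
\|v(t)\|+\|\chi(t)-\chi_{E_\infty}\|_{L^1}\le Ct^{-c}.
\]
The state $v=0$, $\chi=\chi_{E_\infty}$ with a suitable constant $\mu$ is a stationary weak solution, for a suitable area measure. Its interface is contained in finitely many circles, arcs or segments of one common curvature. The arcs and segments meet $\partial\Omega$ orthogonally.
\end{enumerate}
\end{theorem}

In particular, a global strong solution that keeps a positive distance from $\partial\Omega$ converges. No bound on higher norms or on the distance between different parts of the interface is required.

\begin{proof}
\emph{Step 1: decay from a gradient inequality.} By (W2), (W4) and the inequalities of Korn and Poincar\'e,
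\begin{equation}\label{eq:D}
\|v\|^2+\|\nabla\mu\|^2+S^2+\|\partial_t\chi\|_{-1}^2\le C\cD\quad\text{a.e.}
\end{equation}
Let $e_*\in\R$ and $y=\cE-e_*$. Suppose that on some interval $y\ge0$ and $\cD\ge\Theta(y)$ a.e., where $\Theta$ is continuous, increasing and positive for $y>0$. Then $\sqrt\cD\le-y'\,\Theta(y)^{-1/2}$ where $y>0$, and $\cD=0$ a.e.\ where $y=0$. As $y$ is monotone, \eqref{eq:D} and \eqref{eq:interp} give, for $t<t'$ in that interval,
\begin{equation}\label{eq:loj}
\|\chi(t')-\chi(t)\|_{L^1}\le C\Bigl(\int_0^{y(t)}\frac{dr}{\sqrt{\Theta(r)}}\Bigr)^{2/3},\qquad t'-t\le\int_{y(t')}^{y(t)}\frac{dr}{\Theta(r)}.
\end{equation}
The second inequality holds as long as $y(t')>0$.

Let $\cE_\infty=\lim_{t\to\infty}\cE(t)$. Averaging the inequality in (W1) over $t'\in(t-1,t)$ gives
\begin{equation}\label{eq:v}
\|v(t)\|^2\le C\int_{t-1}^t\cD\le C(\cE(t-1)-\cE_\infty).
\end{equation}

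\emph{Step 2: a limit point in case (i).} Since $\cD$ is integrable, there are $d>0$ and $t_k\to\infty$ with $\cD(t_k)\to0$ and $\dist(\spt\fa_{t_k},\partial\Omega)\ge d$, at which (W3), (W4) and \eqref{eq:D} hold. By (W3) we can choose regular pairs $(E_k,w_k)$ with $|E_k|=|E_0|$ and
\[
\|\chi_{E_k}-\chi(t_k)\|_{L^1}\to0,\qquad P(E_k;\Omega)\to\cE_\infty,\qquad\|\nabla w_k\|\to0.
\]
By the lower density bound we can also arrange $\dist(\Sigma_k,\partial\Omega)\ge d/2$. We apply Lemma~\ref{lem:density} and (K1), or its planar analogue, to $\hat E_k$. Along a subsequence, $E_k$ converges in $L^1$ to a spherical state $E_\infty$ with $P(E_\infty;\Omega)=\cE_\infty$.

\emph{Step 3: convergence in case (i).} Let $\rho$ and $\omega$ be as in Proposition~\ref{prop:sph} for $E_\infty$, and put $y=\cE-\cE_\infty$. Consider a large time $t$ with $\|\chi(t)-\chi_{E_\infty}\|_{L^1}\le\rho/2$.

If $\cD(t)$ is below a small constant, then $S(t)$ and $|A(t)-\cE_\infty|$ are small by \eqref{eq:D}. We apply Proposition~\ref{prop:sph} to the pairs in (W3) and pass to the limit. This gives $A(t)-\cE_\infty\le C\omega(S(t))$, and so $y\le C\omega(\sqrt\cD)$. Hence $\cD\ge\Theta(y)$, where
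\[
\Theta(y)=cy\quad\text{if }\beta=1,\qquad\Theta(y)=\frac{cy}{\log(1/y)}\quad\text{if }\beta=\tfrac12.
\]
If $\cD(t)$ is not small, the same inequality holds because $y$ is small.

In both cases $\int_0^y\Theta^{-1/2}\le Cy^{1/3}$. We start from $t_k$ with $k$ large. The first inequality in \eqref{eq:loj} and the continuity of $\chi$ show that $\|\chi(t)-\chi_{E_\infty}\|_{L^1}$ never reaches $\rho/2$. So \eqref{eq:loj} holds on $[t_k,\infty)$, and its second inequality gives $y(t)\le Ce^{-ct^\beta}$. The estimate for $\chi$ follows from the first inequality and that for $v$ from \eqref{eq:v}. Finally, $A-\cE_\infty=y-\frac12\|v\|^2$.

\emph{Step 4: case (ii).} Choose $t_k$ and $(E_k,w_k)$ as in Step 2, without the condition at the wall. Proposition~\ref{prop:plane} shows $\cE_\infty\in\mathcal C$. As $\mathcal C$ is finite, it also gives $|A(t)-\cE_\infty|\le CS(t)^\alpha$ whenever $t$ is large and $\cD(t)$ is small. Hence $\cD\ge cy^{2/\alpha}$ for a.e.\ large $t$. Since $1<2/\alpha<2$, \eqref{eq:loj} and \eqref{eq:v} give convergence at an algebraic rate.

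The limit $E_\infty$ is the limit of the sets $E_k$. Along a subsequence, $w_k$ converges to a constant in $H^1$. The components of $\Sigma_k$ converge in $C^1$ to curves of the stated form, by the proof of Proposition~\ref{prop:plane}. So the limit is admissible with $S=0$.
\end{proof}

Close to a single sphere the condition at the wall holds automatically, and the constants are uniform.

\begin{theorem}\label{thm:stab}
Let $n=2,3$ and let $B$ be a ball with $\overline B\subset\Omega$. There are $\delta_0,C,c>0$ with the following property. Suppose that
\[
\delta:=\|v_0\|^2+|E_0\triangle B|+(P(E_0;\Omega)-P(B))_+\le\delta_0.
\]
Then for every weak solution there is a ball $B_\infty$ with $\overline{B_\infty}\subset\Omega$ and $|B_\infty\triangle B|\le C\delta^{1/3}$ such that, for a.e.\ $t>0$,
\[
\|v(t)\|^2+\|\chi(t)-\chi_{B_\infty}\|_{L^1}^3+|A(t)-P(B_\infty)|\le C\delta e^{-ct}.
\]
\end{theorem}

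\begin{proof}
We first recall why $P(E;\Omega)\ge P_1(|E|)$ if $|E\triangle B|$ is small. Let $B=B_R$ and $\overline{B_{R'}}\subset\Omega$ be concentric, with $R'>R$, and put $\ell(r)=|E\setminus B_r|$. Fix a small $\kappa>0$. If $\ell(R)$ is small, there is a positive measure set of $r\in(R,R')$ with $-\ell'(r)\le\kappa\ell(r)^{1-1/n}$, since otherwise $\ell^{1/n}$ would become negative. We cut $E$ along $\partial B_r$. The isoperimetric inequalities in $\R^n$ and in $\Omega$ give
\[
P(E;\Omega)\ge P_1(|E|-\ell(r))+(c-2\kappa)\ell(r)^{1-1/n}\ge P_1(|E|).
\]

Now let $e_*=P_1(|E_0|)$ and $y=\cE-e_*$, so that $y(0)\le C\delta$. As long as $\|\chi(t)-\chi_B\|_{L^1}$ stays below a small constant, we have $A(t)\ge e_*$ by the above. Thus $y\ge\frac12\|v\|^2\ge0$. As in Step 3 of the previous proof, Proposition~\ref{prop:sph} with $E_*=B$ gives $\cD\ge cy$. By \eqref{eq:loj}, $\|\chi(t)-\chi(0)\|_{L^1}\le C\delta^{1/3}$. For small $\delta_0$ these estimates therefore hold for all times.

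Hence $y(t)\le C\delta e^{-ct}$, and $\chi(t)$ converges at the stated rate to some $\chi_{B_\infty}$. By Proposition~\ref{prop:sph}, the set $B_\infty$ has positive distance from $\partial\Omega$. By lower semicontinuity, $P(B_\infty)\le e_*=P_1(|B_\infty|)$. So $B_\infty$ is a ball.
\end{proof}

\appendix
\section{Existence of Weak Solutions}

The construction combines the time discretization of \cite{AR} with De Giorgi's variational interpolation \cite{AGS}, as was done in \cite{HS,AP}. We include it because we need the approximation property (W3).

\begin{theorem}\label{thm:exist}
For all data as in Definition~\ref{def:weak} there is a weak solution.
\end{theorem}

\begin{proof}
\emph{Step 1: the scheme.} Let $h\in(0,\frac12)$. We start from $E_0$ and from solenoidal fields $v_0^h\in H^1_0$ with $v_0^h\to v_0$ in $L^2$ and $h\|\nabla v^h_0\|^2\le1$. Suppose that $(E_-,v_-)$ is given, and write $\chi_-=\chi_{E_-}$. For $\tau\in(0,h]$ let $E_\tau$ attain
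\[
J(\tau)=\min_{|E|=|E_0|}\Bigl\{P(E;\Omega)+\frac1{2\tau}\|\chi_E-\chi_-+\tau\Div(\chi_-v_-)\|_{-1}^2\Bigr\}.
\]
We select $E_\tau$ measurably in $\tau$. Let $\mu_\tau$ solve the weak Neumann problem
\[
\Delta\mu_\tau=\tau^{-1}(\chi_{E_\tau}-\chi_-)+\Div(\chi_-v_-).
\]
Then $\mu_\tau\in W^1_6(\Omega)\subset C^{1/2}(\overline\Omega)$. Replacing $E_\tau$ by $E$ thus increases the second term in $J$ by at most $C_\tau|E\triangle E_\tau|$. After the usual volume adjustment, $E_\tau$ is an almost minimizer of the relative perimeter.

For $n\le3$ the interface of such a set is a $C^1$-hypersurface up to $\partial\Omega$, which it meets orthogonally \cite{DPM1,DPM2}. For a suitable additive constant in $\mu_\tau$, the Euler-Lagrange equation is $H=\mu_\tau$. By Schauder theory, $(E_\tau,\mu_\tau)$ is a regular pair.

The function $J$ is locally Lipschitz, $J(0+)=P(E_-;\Omega)$, and $J(\tau)=P(E_\tau;\Omega)+\frac\tau2\|\nabla\mu_\tau\|^2$. Differentiating the functional in $\tau$ at the minimizer gives, for a.e.\ $\tau$,
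\begin{equation}\label{eq:DG}
J'(\tau)=-\tfrac12\|\nabla\mu_\tau\|^2+\int_\Omega\chi_-v_-\cdot\nabla\mu_\tau .
\end{equation}
We put $E_+=E_h$. By the Lax-Milgram lemma there is a solenoidal $v_+\in H^1_0$ that solves, against solenoidal test functions,
\[
\frac{v_+-v_-}h+v_-\cdot\nabla v_+-\Div(2\eta(\chi_-)Dv_+)=-\frac{\chi_-}h\int_0^h\nabla\mu_\tau\,d\tau .
\]
We test with $v_+$ and add the integral of \eqref{eq:DG}. The coupling terms leave at most
\[
\|v_+-v_-\|\int_0^h\|\nabla\mu_\tau\|\,d\tau\le\tfrac12\|v_+-v_-\|^2+\tfrac h2\int_0^h\|\nabla\mu_\tau\|^2d\tau .
\]
With $\cE_\pm=\frac12\|v_\pm\|^2+P(E_\pm;\Omega)$ we obtain
\begin{equation}\label{eq:disc}
\cE_++h\int_\Omega2\eta(\chi_-)|Dv_+|^2+\frac h2\|\nabla\mu_h\|^2+\frac{1-h}2\int_0^h\|\nabla\mu_\tau\|^2d\tau\le\cE_- .
\end{equation}

\emph{Step 2: compactness.} Iterate the scheme. Let $v^h,\chi^h,\mu^h,\cE^h$ be the piecewise constant interpolants of $v_+,\chi_{E_+},\mu_h,\cE_+$. At $t=kh+\tau$ let $(\tilde E^h(t),w^h(t))$ be the pair $(E_\tau,\mu_\tau)$ of the current step.

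By \eqref{eq:disc} and Lemma~\ref{lem:density}, $v^h$ is bounded in $L^\infty(L^2)\cap L^2(H^1_0)$, and $\mu^h,w^h$ are bounded in $L^2_{\rm loc}(H^1)$. The equations bound the difference quotients of $\chi^h$ in $L^2_{\rm loc}((H^1)')$, and those of $v^h$ in $L^{4/3}_{\rm loc}((H^1_0\cap L^2_\sigma)')$. We use \eqref{eq:interp} and the theorems of Arzel\`a-Ascoli, Aubin-Lions and Helly. Along a subsequence,
\begin{gather*}
\chi^h\to\chi\ \text{in }L^\infty_{\rm loc}(L^1),\qquad v^h\to v\ \text{in }L^2_{\rm loc}(L^2),\qquad\cE^h\to\cE\ \text{a.e.},\\
\mu^h\rightharpoonup\mu,\quad w^h\rightharpoonup w\ \text{in }L^2_{\rm loc}(H^1).
\end{gather*}
The limit satisfies (W2), and it satisfies (W1) with $w$ in place of $\mu$. Next,
\begin{gather*}
\|\chi_{E_\tau}-\chi_-\|_{-1}\le\tau(\|\nabla\mu_\tau\|+\|v_-\|),\\
|P(E_\tau;\Omega)-P(E_-;\Omega)|\le\tfrac\tau2\|\nabla\mu_\tau\|^2+\int_0^h|J'|.
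\end{gather*}
Both right-hand sides tend to zero in $L^1_{\rm loc}$ as functions of $t$. So along a further subsequence, for a.e.\ $t$,
\[
\chi_{\tilde E^h(t)}\to\chi(t),\qquad P(\tilde E^h(t);\Omega)\to\cE(t)-\tfrac12\|v(t)\|^2.
\]
Put $S(t)=\liminf_h\|\nabla w^h(t)\|$. Then \eqref{eq:disc}, lower semicontinuity and Fatou's lemma give the inequalities in (W4).

\emph{Step 3: the law $\mu=H$.} We use two known results. Suppose that $(E_k,w_k)$ are regular pairs of bounded perimeter, with $E_k\to E$ in $L^1$ and $w_k\rightharpoonup w_*$ in $H^1$. By Sch\"atzle \cite[Theorem 1.1]{Sch}, any varifold limit of the interfaces is integral in $\Omega$. Its mean curvature lies in $L^4_{\rm loc}$ and is given by $w_*$ on the reduced boundary $\partial^*E$. By R\"oger \cite[Proposition 3.1]{Ro}, any two such varifolds have the same mean curvature a.e.\ on $\partial^*E$. Therefore the functional $Y\mapsto\int_E\Div(w_*Y)$ on $C_0^\infty(\Omega)^n$ depends only on $E$. For $\chi_E=\chi(t)$ we denote it by $\ell_t$.

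Fix $Y$ and let $g^h(t)=\int_\Omega\chi^h\Div(\mu^hY)$. By \eqref{eq:GT}, $g^h$ is uniformly bounded. For a.e.\ $t$ it converges to $\ell_t(Y)$ along every subsequence on which $\|\mu^h(t)\|_{H^1}$ is bounded. On a bounded time interval, the set where $\|\mu^h(t)\|_{H^1}>K$ has measure at most $C/K^2$. So $g^h\to\ell_t(Y)$ in measure. Comparing with the weak limit of $g^h$ gives $\ell_t(Y)=\int_\Omega\chi\Div(\mu Y)$ for a.e.\ $t$.

The same argument applies to $w^h$. Hence $\int_\Omega\chi\Div((\mu-w)Y)=0$ for a.e.\ $t$ and all $Y$, and we may replace $w$ by $\mu$ in (W1).

Finally, for a.e.\ $t$ choose a subsequence along which $\|\nabla w^h(t)\|\to S(t)$ and the area measures of $\tilde E^h(t)$ converge to a measure $\fa_t$. The pairs $(\tilde E^h(t),w^h(t))$ verify (W3), and $\fa_t(\overline\Omega)=\cE(t)-\frac12\|v(t)\|^2$.
\end{proof}

\end{document}
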